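\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\title{Automorphisms of affine three-space preserving a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{exa}[prop]{Example}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbf k}
\newcommand{\OO}{\mathcal O}
\newcommand{\bK}{\overline K}
\newcommand{\bS}{\overline S}
\newcommand{\tG}{\widetilde G}
\newcommand{\tM}{\widetilde M}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
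\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\begin{abstract}
Blanc and Stampfli determined when the automorphisms of the affine plane preserving a curve form an algebraic group, and raised the same problem in dimension three. We treat this problem in characteristic zero. If a surface of $\A^3$ is not invariant under an action of the additive group, its stabiliser is, up to finite index, a torus, $\Z$, $\GG_m\times\Z$, or a free product of three groups of order two. When the stabiliser is not algebraic, the surface is the preimage of a curve under a fibration $\A^3\to\A^2$ by punctured lines. We list all surfaces that give the last two groups.
\end{abstract}

\maketitle

\section{Introduction}
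Let $\K$ be an algebraically closed field of characteristic zero. A \emph{surface} $X\subset\A^3$ is here the zero set of a non-constant square-free polynomial; it may be singular or reducible. Our subject is the group $\Aut(\A^3,X)$ of polynomial automorphisms that map $X$ onto itself. A subgroup of $\Aut(\A^n)$ is \emph{bounded} if the degrees of its elements are bounded, and \emph{algebraic} if it is moreover closed.

The starting point is a theorem of Blanc and Stampfli \cite[Theorem~1]{BS15}. For a curve $\Gamma\subset\A^2$, the group $\Aut(\A^2,\Gamma)$ is algebraic, unless $\Gamma$ has an equation in $\K[x]$ in suitable coordinates, in which case the group consists of triangular automorphisms. The exceptional curves, which they call fences, are those invariant under a non-trivial $\GG_a$-action \cite{Ren68}.

Accordingly, we call $X\subset\A^3$ a \emph{fence} if it is invariant under a non-trivial $\GG_a$-action on $\A^3$. The ring of invariants of such an action is a polynomial ring \cite{Miy85}. A fence is therefore the preimage of a curve under a morphism $\A^3\to\A^2$ with general fibre $\A^1$. We call $X$ a \emph{punctured fence} if it is the preimage of a curve under a morphism $\A^3\to\A^2$ with general fibre $\A^1_*=\A^1\setminus\{0\}$.

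\begin{thm}\label{Thm:Main}
For every surface $X\subset\A^3$, exactly one of the following holds:
\begin{enumerate}[$i)$]
\item The surface $X$ is a fence, and $\Aut(\A^3,X)$ contains $\GG_a^n$ for every $n$.
\item The group $\Aut(\A^3,X)$ is algebraic, and its identity component is a torus.
\item The surface $X$ is a punctured fence, and $\Aut(\A^3,X)$ contains a normal torus with infinite, virtually free quotient.
\end{enumerate}
In particular, $\Aut(\A^3,X)$ is algebraic if and only if $X$ is not a fence and every cyclic subgroup of $\Aut(\A^3,X)$ is bounded.
\end{thm}

It is suggested in \cite[\S3.2]{BS15} that a surface with non-algebraic stabiliser should have an $\A^1$-fibration. The classical Markov cubics (see \cite{EH74} and \cite[\S17]{FK18}) show that this is too much to ask, as does Example~\ref{Exa:Z}. By Theorem~\ref{Thm:Main}, allowing punctured lines is the only change needed in the type of the fibres.

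Theorem~\ref{Thm:Main} is proved in Section~\ref{Sec:Main}, after some preparation in Section~\ref{Sec:Rem}. In Section~\ref{Sec:Class} we determine the groups of case $iii)$, and also the surfaces whenever the group is not virtually cyclic.

\begin{thm}\label{Thm:Class}
Let $X$ be as in case $iii)$ of Theorem~$\ref{Thm:Main}$. Up to an automorphism of $\A^3$, exactly one of the following holds, where $P$ denotes a square-free polynomial in one variable:
\begin{enumerate}[$i)$]
\item The surface $X$ has equation $P(z)(ax^2+bxy+cy^2)=0$, where $a,b,c\in\K[z]$ have no common factor and the Pell equation
\[r^2-(b^2-4ac)s^2=1\]
has a solution $r,s\in\K[z]$ with $r\notin\K$. The group $\Aut(\A^3,X)$ contains $\K^*\times\Z$ with finite index.
\item The surface $X$ has equation $P(f)=0$, where, for some $a,b,c\in\K$,
\begin{align*}
f&=xyz+x^2+y^2+z^2+ax+by+cz,\quad\text{or}\\
f&=x+z+q\,(y+c-q)\quad\text{with } q=a(y^2-xz)+b,\ a\neq0.
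\end{align*}
The group $\Aut(\A^3,X)$ contains $\Z/2\Z*\Z/2\Z*\Z/2\Z$ with finite index.
\item The group $\Aut(\A^3,X)$ contains $\Z$ with finite index.
\end{enumerate}
Conversely, every surface listed in $i)$ or $ii)$ has the stated group, and case $iii)$ occurs.
\end{thm}

The first family in $ii)$ is that of Fricke and Markov. I have not met the second one in the literature. For $a=1$ and $b=0$, one of its three involutions is Nagata's automorphism, up to a change of sign (Remark~\ref{Rem:Nagata}).

The closest earlier result in dimension three concerns the identity component. Perepechko \cite{Per26} proved that $\Aut^\circ(Y)$ is a torus for every affine variety $Y$ without $\GG_a$-action; normal surfaces had been treated by Perepechko and Zaidenberg \cite{PZ22}. Applied to $\A^3\setminus X$, this accounts for the torus in Theorem~\ref{Thm:Main}. The new content here is the description of the group of components and of the surfaces, and we do not use \cite{Per26}.

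Our method is to study the generic level surface of the equation of $X$. For affine surfaces, Cantat and Jang \cite{CJ24} describe parabolic automorphisms, and Abboud \cite{Abb25} shows that the torus and the cubics of Markov type are the only smooth ones that are completed by a cycle and have a non-elementary group. Section~\ref{Sec:Infinity} adapts such results, and the weighted graph arguments of \cite{PZ22}, to a non-closed field and to semilinear automorphisms. It uses the integral affine structure of a boundary cycle, as in \cite{GHK15}. The valuative argument of Section~\ref{Sec:Markov} is inspired by the skeleton of a volume form \cite{KS06} and by the tropical dynamics of Markov surfaces \cite{Jan23}.

Unlike \cite{BS15}, we do not treat positive characteristic. We also give no normal form in case $iii)$ of Theorem~\ref{Thm:Class}.

\section{Reminders on the generic level surface}\label{Sec:Rem}
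\subsection{The generic level surface}
Let $F$ be the equation of $X$. We view $G=\Aut(\A^3,X)$ as a group of automorphisms of $A=\K[x,y,z]$. The integral closure of $\K[F]$ in $A$ is a polynomial ring $\K[f]$, and $K=\K(f)$ is algebraically closed in $\K(x,y,z)$ \cite{AP07}. Write $F=P(f)$, and translate $f$ so that the roots of $P$ have sum zero. Then $g(f)=\chi(g)f$ for a character $\chi\colon G\to\K^*$. Put
\[S=\Spec(A\otimes_{\K[f]}K),\qquad \bS=S_{\bK},\qquad \Gal=\Gal(\bK/K).\]
The $K$-surface $S$ is smooth, affine, geometrically integral and factorial. By Tsen's theorem, $K$ is a $C_1$-field.

An \emph{$\A^1$-fibration} (respectively \emph{$\A^1_*$-fibration}) of $S$ is a surjective $K$-morphism onto a smooth \emph{affine} curve $C$ with geometric generic fibre $\A^1$ (respectively $\A^1_*$). An element of $G$ \emph{preserves} it if it preserves the field $K(C)$.

\begin{lem}\label{Lem:NoGa}
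If $X$ is not a fence, then $S$ has no non-trivial $\GG_a$-action and no $\A^1$-fibration, and $\bS$ is isomorphic neither to $\A^2$ nor to $\A^1\times\A^1_*$.
\end{lem}
\begin{proof}
A non-zero locally nilpotent derivation of $\OO(S)$, multiplied by a suitable element of $\K[f]$, gives one of $A$ that kills $F$. An $\A^1$-fibration has generic fibre $\A^1_{K(C)}$, and clearing denominators gives such a derivation of $\OO(S)$. Forms of $\A^2$ are trivial in characteristic zero \cite{Kam75}. If $\bS\simeq\A^1\times\A^1_*$, the subalgebra generated by the units descends to $K$ and defines an $\A^1$-fibration.
\end{proof}

\begin{rem}\label{Rem:Bounded}
Let $\mathcal F$ be a finite extension of $\K(x,y,z)$, generated as a field by a finite-dimensional $\K$-subspace $U$. The elements of $G$ that extend to automorphisms of $\mathcal F$ preserving $U$ form a bounded group. Indeed, $x,y,z$ are quotients of elements of a stable finite-dimensional subspace, on which an extension of the valuation $-\deg$ takes finitely many values.
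\end{rem}

\subsection{Logarithmic forms}
We call a rational $p$-form ($p\ge1$) on a smooth $\K$-variety $Y$ \emph{logarithmic} if, over a finite extension of $\K(Y)$, it is a $\K$-linear combination of forms $\dlog a_1\wedge\dots\wedge\dlog a_p$. Let $E$ be a prime divisor on a smooth birational model of $Y$, and let $E'$ lie above $E$ in this extension. At the generic point of $E'$, the pull-back of $\Omega^p(\log E)$ is $\Omega^p(\log E')$, and residues are multiplied by the ramification index. So a logarithmic form has at most a simple pole along $E$, and it is regular along $E$ if and only if its residue along $E'$ vanishes.

\begin{lem}\label{Lem:Log}
$1)$ A logarithmic form that is regular on $\A^3$ is zero.

$2)$ If $Y$ carries a non-zero regular logarithmic form of top degree, then $Y$ has no non-empty open subset $Z\times\A^1$. If this holds for $Y=\A^3\setminus X$, then $X$ is not a fence.
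\end{lem}
\begin{proof}
The first assertion follows from $H^0(\PP^3,\Omega^p(1))=0$. For the second, a non-zero regular form of top degree on $Z\times\A^1$ has a pole of order at least two along $Z\times\{\infty\}$, and a non-trivial $\GG_a$-action on an affine variety yields such an open subset.
\end{proof}

\begin{lem}\label{Lem:Mult}
Let $g\in\ker\chi$, and suppose that $g(a)=ua$ with $0\ne a\in\OO(\bS)$ and $u\in\bK$. If $u\in K$, or if $a$ is a unit, then $u\in\K$.
\end{lem}
\begin{proof}
Let $K'/K$ be a finite Galois extension over which $a$ is defined, and let $A'$ be the integral closure of $A$ in $K'(S)$. We can scale $a$ so that $a\in A'$. Then $u^na=g^n(a)\in A'$ for all $n\in\Z$, so $u$ is a unit of $A'$. If $u\in K$, this gives $u\in A^*=\K^*$.

Suppose that $a$ is a unit of $\OO(\bS)$. The form
\[\omega=\sum_{\sigma\in\Gal(K'/K)}\dlog\sigma a\wedge\dlog\sigma u\]
is a logarithmic form on $\A^3$. Its residue along a prime divisor $E'$ of $\Spec A'$ is $\sum\ord_{E'}(\sigma a)\dlog(\sigma u|_{E'})$. If $f$ is non-constant on $E'$, the orders vanish. Otherwise the functions $\sigma u|_{E'}$ are constant. Thus $\omega=0$ by Lemma~\ref{Lem:Log}.

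Write $\dlog\sigma u=\phi_\sigma\,df$ with $\phi_\sigma\in K'$. The relative form $\sum\phi_\sigma\dlog\sigma a$ on $\bS$ is zero. Taking its residue along a boundary curve $E$ of a smooth completion of $\bS$, we find that $a_E=\prod_\sigma(\sigma a)^{\ord_E\sigma a}$ satisfies $g(a_E)\in\K^*a_E$. Let $N$ be the integer matrix $(\ord_E\sigma a)_{E,\sigma}$. The divisors of the $a_E$ are the columns of $NN^t$, which span the same $\mathbb Q$-space as those of $N$. Hence a positive power of $a$ is a monomial in the $a_E^{\pm1}$, up to $\bK^*$, and the same power of $u$ lies in $\K$.
\end{proof}

\subsection{Completions}
A \emph{completion} is a smooth projective surface $V$ over $\bK$ with a simple normal crossing divisor $B$ such that $V\setminus B=\bS$. The boundary $B$ is connected and supports an ample divisor \cite{Goo69}. We identify a boundary curve with its strict transforms on other completions. A completion is \emph{good} if the action of $\Gal$ extends to it, and no element of $\Gal$ fixes a node of $B$ and exchanges the two curves through it. Blowing up all nodes of a completion defined over $K$ gives a good one, and blowing up Galois orbits preserves goodness.

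Let $\tG$ be the group of all extensions of elements of $G$ to ring automorphisms of $\OO(\bS)$. It contains $\Gal$ as a normal subgroup with quotient $G$, and it acts on the set of completions and on the set of boundary curves.

\begin{defn}
A point $p$ of a boundary curve $E$ is \emph{essential} if it is a node of the boundary on every completion where $E$ appears. The curve $E$ is \emph{special} if it is not rational, or has at least three essential points, or has exactly two essential points and these are exchanged by an element of $\Gal$.
\end{defn}

The \emph{branch} at a node $p\in E$ is the connected component of $B-E$ through $p$.

\begin{lem}\label{Lem:Special}
$1)$ If a node $p\in E$ is not essential, its branch can be contracted, giving a completion on which $p$ is not a node.

$2)$ A boundary curve that is missing from some completion is rational and has at most two essential points.

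$3)$ Every special curve appears on every good completion. The special curves thus form a finite $\tG$-stable set.
\end{lem}
\begin{proof}
$1)$ Let $V_1$ be a completion on which $p$ is not a node, and take a common blow-up of $V$ and $V_1$. There, the preimage of the branch is the fibre over $p\in V_1$. Near the branch, $V$ is therefore obtained from $V_1$ by blow-ups over $p$.

$2)$ Blow up the successive centres of the curve. When it first appears, it is rational and contains at most two nodes.

$3)$ Do the same with Galois orbits, starting from a good completion. If an element of $\Gal$ exchanged the two nodes of the new curve, the previous completion would not be good.
\end{proof}

Suppose that there is a special curve, or a cycle in the dual graph of the boundary. On a completion containing all special curves, the \emph{core} is the smallest connected subgraph that contains these curves and all cycles. A blow-up either subdivides an edge of the core or leaves it unchanged. Up to subdivision, the core is thus independent of the completion, and $\tG$ acts on it.

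\begin{lem}\label{Lem:Chain}
Let $T_1,\dots,T_r$ be a chain of rational boundary curves that is not negative definite. Let $T_{r+1}$ be a smooth germ transversal to $T_r$ at a point not on $T_{r-1}$. After a canonical sequence of blow-ups of nodes of $T_1+\dots+T_{r+1}$, and renumbering, there is a $\PP^1$-fibration with a fibre $\sum_{i=1}^jm_iT_i$, where $j\le r$ and $m_1=m_j=1$.
\end{lem}
\begin{proof}
Define $e_i\in\Z^2$ by $e_0=(1,0)$, $e_1=(0,1)$ and
\begin{equation}\label{Eq:Rec}
e_{i-1}+e_{i+1}=-(T_i^2)\,e_i.
\end{equation}
Then $\det(e_i,e_{i+1})=1$, and blowing up $T_i\cap T_{i+1}$ inserts the vector $e_i+e_{i+1}$. Let $m_i$ be the second coordinate of $e_i$. If $m_1,\dots,m_{r+1}$ were all positive, $\sum_{i\le r}m_iT_i$ would be orthogonal to $T_1,\dots,T_{r-1}$ and negative on $T_r$, and the chain would be negative definite. So the vectors turn by an angle of at least $\pi$.

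After subdividing, we have $e_{j+1}=-e_0$ and $m_1,\dots,m_j>0$ for some $j$. Then $m_j=1$, and $\sum_{i\le j}m_iT_i$ is orthogonal to its components. If $j\ge2$, the first $T_i$ with $m_i$ maximal is a $(-1)$-curve, by \eqref{Eq:Rec}. Contracting such curves repeatedly, we reach a smooth rational curve of self-intersection $0$, which is a fibre of a $\PP^1$-fibration.
\end{proof}

\section{Semilinear automorphisms and the proof of Theorem~\ref{Thm:Main}}\label{Sec:Main}
Until the proof of Theorem~\ref{Thm:Main}, we assume that $X$ is not a fence.

\subsection{The action at infinity}\label{Sec:Infinity}
A subgroup of $G$ is \emph{generically bounded} if it preserves a finite-dimensional $K$-subspace that generates the $K$-algebra $\OO(S)$.

\begin{prop}\label{Prop:Tri}
One of the following holds:
\begin{enumerate}[$a)$]
\item The group $G$ is generically bounded.
\item A subgroup of finite index of $G$ preserves an $\A^1_*$-fibration of $S$.
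\item We have $\OO(\bS)^*=\bK^*$, there is an $\A^1_*$-fibration $S\to\A^1_K$, and $G$ has a generically bounded normal subgroup $G_0$ with $G/G_0$ virtually free. If $G/G_0$ is not virtually cyclic, $S$ is the complement of a triangle of $K$-lines in a smooth cubic surface.
\end{enumerate}
\end{prop}

\begin{proof}
{\it Step $1$: a minimal completion.} Take a good completion, and let $B^c$ be its core. If the core is not defined, the dual graph is a tree without inversions, and we let $B^c$ be a component fixed by $\Gal$. The rest of $B$ consists of trees hanging on $B^c$. Conjugate curves in these trees lie at the same distance from $B^c$, so they are disjoint. We contract Galois orbits of $(-1)$-curves outside $B^c$ that contain at most two nodes, as long as possible. The completion $(V,B)$ remains good. By Lemma~\ref{Lem:Special}, every branch without a component in $B^c$ is now attached at an essential point.

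Suppose that the core is not defined. Then no curve is special, and induction on the distance from $B^c$ shows that $\Gal$ fixes every component. We can thus contract, over $K$, the branches at non-essential nodes, until $B$ is a chain of rational curves. By Tsen's theorem there is a germ $T_{r+1}$ over $K$ as in Lemma~\ref{Lem:Chain}. That lemma applies, and $j<r$, because $B$ supports an ample divisor. We obtain an $\A^1$-fibration of $S$, contrary to Lemma~\ref{Lem:NoGa}. So the core is defined.

\smallskip
{\it Step $2$: reduction to a cycle.} Let $\mathcal E$ be the sum of the special curves. Suppose first that $B-\mathcal E$ is negative definite. The spaces
\[W_m=\{a\in\OO(S)\mid \ord_E(a)\ge-m\text{ for every special curve }E\}\]
are $G$-stable and exhaust $\OO(S)$. If $D$ is the part of the polar divisor of $a\in W_m$ supported on $B-\mathcal E$, then $D^2+m\,\mathcal E\cdot D\ge0$. This leaves finitely many possibilities for $D$. So $W_m$ is finite-dimensional and $a)$ holds.

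Assume now that $B-\mathcal E$ is not negative definite. We claim that every node of a non-special curve is essential. Otherwise its branch is a contractible tree with a component in the core, so it contains a special curve $E'$. By Lemma~\ref{Lem:Special}, $E'$ has exactly two essential points, which are conjugate. One of the two corresponding branches lies in the contractible tree, so both are negative definite. The other branches of $E'$ are contractible. Hence $B-E'$ is negative definite, a contradiction.

Consequently, either $B$ is a cycle without special curves, or $B-\mathcal E$ is a disjoint union of chains. In the second case, let $T=T_1+\dots+T_r$ be one of them that is not negative definite, numbered so that $T_r$ meets a special curve $T_{r+1}$. No element of $\Gal$ reverses $T$, since $V$ is good and no $T_i$ is special. Apply Lemma~\ref{Lem:Chain} to $T$ and to its conjugates. The conjugates of the resulting fibre $\Phi$ are equal to $\Phi$ or disjoint from it, so the fibration descends to $K$. The image of $S$ is affine, as $\Phi\subset B$. By Lemma~\ref{Lem:NoGa} we have $\Phi\cdot B\ne1$. So the other end of $T$ is also attached to a special curve $T_0$, and we have an $\A^1_*$-fibration whose horizontal boundary curves are $T_0$ and $T_{j+1}$.

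A subgroup of finite index of $\tG$ preserves the oriented arc of the core that runs along $T$ from $T_0$ to $T_{r+1}$. Let $g$ belong to it. Replacing $g$ by its inverse if necessary, we may assume that $g(T_{j+1})$ is equal to $T_{j+1}$ or lies beyond it on this arc. Let $\phi$ be a non-constant function on the base with poles only at the image of $\Phi$. It has no pole along $T_0$ or $g(T_{j+1})$. Hence $g^{-1}(\phi)\in\OO(\bS)$ has no pole along $T_0$ or $T_{j+1}$, and is constant on the fibres. So $g$ preserves the fibration, and $b)$ holds.

\smallskip
{\it Step $3$: the affine structure of a cycle.} We are left with a cycle $B=B_1+\dots+B_n$ without special curves, where we may assume $n\ge3$. The group $\Gal$ preserves its orientation. Index the curves periodically by $\Z$ and define $(e_i)_{i\in\Z}$ by \eqref{Eq:Rec}. There is $M\in\SL_2(\Z)$ with $e_{i+n}=Me_i$. Repeating the coefficients of an ample divisor periodically shows that long subchains of the infinite chain are not negative definite. By the first paragraph of the proof of Lemma~\ref{Lem:Chain}, the angle of $e_i$ tends to $\pm\infty$ with $i$.

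Let $\widetilde{\SL}_2(\Z)$ be the group of lifts of $\SL_2(\Z)$ to the real line of angles. The translation $\rho$ by $\pi$ is central, with quotient $\PSL_2(\Z)$. The curves obtained by blowing up nodes correspond to the angles of rational rays, modulo the lift $\tM$ of $M$ given by $i\mapsto i+n$. For $g\in\tG$, the boundary of $g(V)$ is a cycle of such curves. So $V$ and $g(V)$ are dominated by a common completion through blow-ups of nodes. Since the self-intersections determine the vectors up to $\GL_2(\Z)$, the orientation-preserving subgroup $\tG^+$ acts on the core through
\[Q=Z(\tM)/\langle\tM\rangle,\]
where $Z(\tM)$ is the centraliser in $\widetilde{\SL}_2(\Z)$. Let $G_0\subset G$ be the image of the kernel of this action. Bounding the pole orders along $B$ shows that $G_0$ is generically bounded, and likewise that $a)$ holds if $\tG^+$ has finite image. Assume that the image is infinite.

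The lifts of elements of $\Gal$ form a cyclic group containing $\tM$. Let $\tM_1$ be its generator that increases angles, with matrix $M_1$. It commutes with the lifts of $\tG^+$. If $M_1$ had no real eigenvector, $\langle\rho\rangle$ would have finite index in $Z(\tM_1)$, and so would $\langle\tM\rangle$, contrary to our assumption. So $\tM_1\theta_0=\theta_0+j\pi$ for some $\theta_0$ and $j\ge1$. If the ray of $\theta_0$ is irrational, $M_1$ is hyperbolic and $\tM_1\theta-\theta-j\pi$ changes sign at $\theta_0$. In all cases there is a rational ray whose angle satisfies $\tM_1\theta\ge\theta+\pi$.

Extract the curves of $\theta$ and $\theta+\pi$ and their conjugates. As in Lemma~\ref{Lem:Chain}, the curves strictly between $\theta$ and $\theta+\pi$ support a fibre, whose conjugates are equal to it or disjoint from it. This gives an $\A^1_*$-fibration $S\to C$ with $C$ geometrically rational.

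If $M\neq\pm1$ has trace $\pm2$, we take for $\theta$ an eigenray of $M$. There are finitely many eigenrays modulo $\tM$, and $Q$ permutes them, so $b)$ holds.

The orders of a unit of $\bS$ along the $B_i$ satisfy \eqref{Eq:Rec}, so they are the values of an $M$-invariant linear form. If $M$ is hyperbolic or $M=-1$, it follows that $\OO(\bS)^*=\bK^*$, and hence $C\simeq\A^1_K$. If $M$ is hyperbolic, $\langle\rho,\tM\rangle$ has finite index in $Z(\tM)$, so $Q$ is virtually cyclic and $c)$ holds. The remaining case is $\tM=\rho^j$ with $j\ge1$.

\smallskip
{\it Step $4$: the case $\tM=\rho$.} Here $Q=\PSL_2(\Z)$ is virtually free. An infinite subgroup of $Q$ has no non-trivial finite normal subgroup, so $\Gal$ acts trivially on the core. The rays $e_0,e_1,e_1-e_0$ give a completion over $K$ whose boundary $B$ is a triangle of $(-1)$-curves. The divisor $B$ is ample, with $B^2=3$. The surface $V$ is rational, so $h^0(K_V+B)=1$. Since $(K_V+B)\cdot B=0$, we get $B\sim-K_V$. So $V$ is a cubic surface and $c)$ holds.

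\smallskip
{\it Step $5$: the case $\tM=\rho^j$ with $j\ge2$.} The rays $\pm e_0,\pm e_1$ give a cycle of $2j$ curves of self-intersection $0$. The connected curve $B_3+\dots+B_{2j-1}$ is disjoint from the fibre $B_1$ and contains the fibre $B_3$, so $j=2$. The fibrations given by $B_1$ and $B_2$ define a birational morphism to $\PP^1\times\PP^1$, which contracts no curve. Hence $\bS\simeq\GG_m^2$.

To obtain $a)$, it suffices to show that $\tG$ acts on $\Lambda=\OO(\bS)^*/\bK^*\simeq\Z^2$ through a finite group. Otherwise, the finite image of $\Gal$ commutes with an element of infinite order, so it lies in $\{\pm1\}$. If it is trivial, then $\Lambda=\OO(S)^*/K^*$ by Hilbert's Theorem~90. This group is generated by the prime factors of the finitely many reducible polynomials $f-c$, which $G$ permutes, a contradiction. If the image is $\{\pm1\}$, then $S=C_1\times C_2$, where each $C_i$ is, by Tsen's theorem, the complement in $\PP^1_K$ of a point of degree two. Then $\Pic(C_1)=\Z/2\Z$ injects into $\Pic(S)=0$, again a contradiction.
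\end{proof}

\subsection{From the generic level surface to $\A^3$}
We say that a group acts \emph{diagonally} on a $\K$-algebra if the algebra is spanned over $\K$ by common eigenvectors.

\begin{lem}\label{Lem:Diag}
Let $R\subset A$ be a finitely generated $\K[f]$-subalgebra, stable under a subgroup $G'\subset G$. Let $W$ be a finite-dimensional $G'$-stable $K$-subspace generating $R_K=R\otimes_{\K[f]}K$, and let $H\subset\GL(W)$ be the $K$-group of automorphisms of $R_K$ that preserve $W$. Assume that $H$ has no $K$-subgroup $\GG_a$. Then $H^\circ$ is a torus, and one of the following holds:

$1)$ A subgroup of finite index of $G'$ acts diagonally on $R$.

$2)$ Some $g\in G'\cap\ker\chi$ acts on $W$ by an element of $H^\circ(K)$ that has an eigenvalue outside $\K$.
\end{lem}
\begin{proof}
The group $H^\circ$ has a Borel subgroup defined over the $C_1$-field $K$ \cite[III.2.2]{Ser97}. Its unipotent radical is split, hence trivial, so $H^\circ$ is a torus. If $\chi(G')$ is finite, a subgroup of finite index of $G'$ acts through $H^\circ(K)$, and it acts diagonally unless $2)$ holds.

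Assume that $\chi(G')$ is infinite, and put $N=\dim_KW$. Call $c\in\K^*$ \emph{regular} if, over a neighbourhood of $c$, the module $W\cap R[1/f]$ is free of rank $N$, generates $R$, and embeds the fibres of $f$ in $\A^N$ so that their closures in $\PP^N$ form a flat family. All but finitely many $c$ are regular. The set of regular values is stable under $\chi(G')$, so it is $\K^*$.

We get a morphism from $\GG_m$ to the Hilbert scheme of $\PP^N$. The preimage of the $\GL_N$-orbit of the fibre over $1$ is constructible and $\chi(G')$-stable, so it is all of $\GG_m$. The family is therefore associated with a torsor under the stabiliser $H_1$ of this fibre. Over $\bK$, the group $H_1$ is isomorphic to $H$, so $H_1^\circ$ is a torus. The torsor thus becomes trivial after a base change $f=s^e$:
\[R\subset R\otimes_{\K[f]}\K[s^{\pm1}]\simeq R_1[s^{\pm1}],\qquad R_1=R/(f-1).\]
Each element of $G'$ lifts to this domain. The lifts multiply $s$ by constants and act on $R_1$ by elements of $H_1(\K[s^{\pm1}])$. For a subgroup of finite index these elements lie in $H_1^\circ$, so every weight vector $a\in R_1$ satisfies $g(a)=cs^ma$ with $c\in\K^*$ and $m\in\Z$.

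The lifts permute the finitely many components of $\{f=0\}$ in the normalisation of $\Spec R$ in the fraction field of $R_1[s^{\pm1}]$. So a subgroup of finite index fixes a valuation $v$ with $v(s)>0$. For its elements, $v(g(a))=v(a)$ forces $m=0$, which gives $1)$.
\end{proof}

\begin{cor}\label{Cor:Bounded}
Let $G_0$ be a generically bounded normal subgroup of $G$. Then $G_0$ is bounded, or $G$ preserves an $\A^1_*$-fibration of $S$.
\end{cor}
\begin{proof}
Apply Lemma~\ref{Lem:Diag} to $R=A$ and $G'=G_0$. In case $1)$, the group $G_0$ is bounded, so assume $2)$. If $\dim H^\circ=2$, then $\bS$ is a smooth affine toric surface, hence $\GG_m^2$ by Lemma~\ref{Lem:NoGa}. The weight vectors are then units, which contradicts Lemma~\ref{Lem:Mult}. So $\dim H^\circ=1$, and by the same lemma $H^\circ$ is not split. Its weights on $\OO(\bS)$ therefore take both signs, and $S\to\Spec\OO(S)^{H^\circ}$ is an $\A^1_*$-fibration. The normal subgroup $G_0\cap\ker\chi$ of $G$ is an infinite subgroup of $H(K)$. So $\OO(S)^{H^\circ}$ consists of the functions having a finite orbit under this subgroup, and it is $G$-stable.
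\end{proof}

\begin{prop}\label{Prop:Fib}
Suppose that a subgroup $G'\subset G$ of finite index preserves an $\A^1_*$-fibration $S\to C$, and put $R=A\cap K(C)$. Then a subgroup of finite index of $G$ has a bounded normal subgroup with quotient $0$ or $\Z$. If $G$ is not bounded, $R$ is a polynomial ring in two variables.
\end{prop}
\begin{proof}
We freely replace groups by subgroups of finite index. Put $L=K(C)$. Since $L$ has transcendence degree two, $R$ is finitely generated \cite{Zar54}. It is normal, and $R_K=\OO(C)$.

We first show that $G'$ may be assumed to act diagonally on $R$. If $C\not\simeq\A^1_K$, apply Lemma~\ref{Lem:Diag} to the functions with poles of order at most $m$ at infinity, for $m$ large. Either $H^\circ$ is trivial, or $C_{\bK}\simeq\A^1_*$ and the weight vectors are units. So Lemma~\ref{Lem:Mult} excludes case $2)$. If $C=\A^1_K$, consider the finite set of points over which the fibration is not \'etale-locally trivial. It is non-empty, since otherwise $\bS\simeq\A^1\times\A^1_*$. Choose a coordinate $a$ on $C$ for which this set has barycentre $0$, and take $W=Ka$. The eigenvalues lie in $K$, so Lemma~\ref{Lem:Mult} again excludes $2)$.

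Let $L'/L$ be the extension, of degree at most two, over which the two points at infinity of the generic fibre are defined. Then $A\otimes_RL'=L'[w^{\pm1}]$. If $L'=L$, put $R'=R$ and $A'=A$. If $L'\ne L$, the units of $A\otimes_RL$ lie in $L$, so $R$ is factorially closed in $A$. A factorially closed subalgebra of $\K[x,y,z]$ is a polynomial ring \cite{CGM15}. We then write $L'=L(\sqrt\Delta)$ with $\Delta\in R$ square-free, which is unique up to $\K^*$, and put $R'=R[\sqrt\Delta]$ and $A'=A[\sqrt\Delta]$. In both cases $R'$ and $A'$ are normal, and the group $G''$ of lifts of $G'$ to $A'$ acts diagonally on $R'$. We may assume that it acts on $R'$ through a torus.

Call a prime divisor of $\Spec A'$ \emph{ordinary} if it dominates a prime divisor of $\Spec R'$, is unramified over it, and is the only one that dominates it. Since $A'[1/d]=R'[1/d][w^{\pm1}]$ for some $d$, all but finitely many of the divisors that do not dominate $\Spec R'$ are ordinary. The ordinary part of $\operatorname{div}(w)$ comes from a divisor on $\Spec R'$. On a normal affine variety with a torus action, every divisor is linearly equivalent to an invariant one. After multiplying $w$ by an element of $L'^*$, we may thus assume that $\operatorname{div}(w)$ is supported on a finite $G''$-stable set of prime divisors. Shrinking $G''$, we get
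\[g(w)=u_gw\quad\text{with }u_g\in A'^*,\qquad\text{for all } g\in G''.\]

If $L'=L$, then $u_g\in\K^*$, and $G$ is bounded by Remark~\ref{Rem:Bounded}. Otherwise, let $v$ be an extension of $-\deg$ to $A'$. A unit of $A'$ has constant norm. If its valuation is zero, so is that of its conjugate, and its trace is constant too. Hence $v$ embeds $A'^*/\K^*$ into $\Z$. Shrinking $G''$ so that it acts trivially on this group, we obtain a homomorphism $g\mapsto v(u_g)$. Its kernel is bounded by Remark~\ref{Rem:Bounded}.
\end{proof}

\begin{rem}\label{Rem:Div}
In case $c)$ of Proposition~\ref{Prop:Tri}, every $f-c$ is prime in $A$, since its factors are units on $S$. Note also that if $R\subset A$ is a $\K[f]$-subalgebra such that $R/(f-c)\to A/(f-c)$ is injective for all $c\in\K$, then $A\cap R_K=R$. Indeed, denominators can be removed one linear factor at a time.
\end{rem}

\begin{proof}[Proof of Theorem~$\ref{Thm:Main}$]
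If a non-zero locally nilpotent derivation $\partial$ kills $F$, the automorphisms $\exp(p(F)\partial)$, with $p$ a polynomial, give $i)$.

Assume that $X$ is not a fence. By Propositions~\ref{Prop:Tri} and~\ref{Prop:Fib} and Corollary~\ref{Cor:Bounded}, a subgroup $G'$ of finite index has a bounded normal subgroup $N$ such that $G'/N$ is free. The closure of $N$ is a linear algebraic subgroup of $G$ containing no $\GG_a$, so its identity component $T$ is a torus. Finite groups and free groups have no non-trivial divisible subgroups. Hence $T\subset N$, and $T$ is the largest divisible subgroup of $G$. So $T$ is normal and $G/T$ is virtually free. If $G/T$ is finite, we have $ii)$.

Otherwise $G/T$ has an element of infinite order. Its lifts generate unbounded groups, because a bounded subgroup of $G$ is virtually contained in a torus, hence in $T$. It remains to see that $X$ is a punctured fence. In case $b)$ of Proposition~\ref{Prop:Tri}, the morphism $\A^3\to\Spec R$ of Proposition~\ref{Prop:Fib} shows this, as $F\in R$. If $b)$ fails, we are in case $c)$. Write the ring of the base of the fibration as $K[a]$, with $a\in A$ of minimal degree. If $a$ were congruent to a constant $a_0$ modulo some $f-c$, then $(a-a_0)/(f-c)$ would have smaller degree. So $a$ is transcendental modulo each $f-c$, and $A\cap K[a]=\K[f,a]$ by Remark~\ref{Rem:Div}. The morphism $(f,a)\colon\A^3\to\A^2$ has general fibre $\A^1_*$, and $X$ is the preimage of a curve.
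\end{proof}

\section{Classification of the non-algebraic stabilisers and the proof of Theorem~\ref{Thm:Class}}\label{Sec:Class}
Let $X$ be as in case $iii)$ of Theorem~\ref{Thm:Main}, and let $T$ be the normal torus. We treat first the case $T\neq1$, and then the case where $T=1$ and $G$ is not virtually cyclic.

\subsection{Torus actions}
\begin{prop}\label{Prop:Torus}
If $T\neq1$, then $X$ is as in case $i)$ of Theorem~$\ref{Thm:Class}$. Conversely, every surface listed there has the stated group.
\end{prop}
\begin{proof}
Torus actions on $\A^3$ are linearisable (\cite{BB67} in rank at least two, \cite{KKMR97} in rank one), so we may assume that $T$ is diagonal. The group $G$ permutes the weights of the normal bundle of the fixed subspace of $T$. The centraliser $G'$ of $T$ therefore has finite index, and contains an element $g$ with $\langle g\rangle$ unbounded. Consider the weights of a non-trivial one-parameter subgroup of $T$. Up to sign and order there are three cases.

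If all three weights are positive, $g$ preserves the finite-dimensional weight spaces of $A$, which is impossible.

Suppose that only the weight of $x$ is positive. Then $x$ divides $g(x)$, so we may assume $g(x)=x$ after composing with an element of $T$. On the plane $x=1$, the map $g$ preserves the curve cut out by $X$. This curve is non-empty, because $F$ is homogeneous and $X$ is not the plane $x=0$. By the theorem of Blanc and Stampfli recalled in the introduction, the iterates of $g$ have bounded degree on this plane. By homogeneity the same holds on $\A^3$, which is impossible.

The weights are thus $(m,n,0)$ with $0<m\le n$. If $m<n$, then $g$ has the form $(c_1x,\,c_2y+p(z)x^l,\,c_3z+c_4)$ and $\langle g\rangle$ is bounded. Hence $m=n$. As this applies to every one-parameter subgroup, $T=\{(tx,ty,z)\}$. So $G'\subset\GL_2(\K[z])\rtimes\Aut(\A^1)$, and $F$ is a binary form in $x,y$ over $\K[z]$. Its degree $d$ is at least $2$, as $X$ is not a fence.

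Suppose that $G'$ acts on $z$ through an infinite group. The splitting field of $F$ is then ramified over at most one point of $\A^1$, so after a translation it is $\K(s)$ with $s^e=z$. The lifts of $G'$ act affinely on $s$ and permute the prime factors of $F$ in $\K[s,x,y]$ up to constants. By Remark~\ref{Rem:Bounded}, $G'$ is bounded, a contradiction.

Passing to finite index, we may thus assume that $G'\subset\GL_2(\K[z])$ preserves each of the $d$ lines defined by $F$ over $\overline{\K(z)}$. Since $g$ is not scalar, $d=2$ and $G'$ is commutative. So $G$ is virtually $\K^*\times\Z$, and $F=P(z)q$ with $q=ax^2+bxy+cy^2$ primitive. Put $\Delta=b^2-4ac$. After scaling $g$ to have determinant $1$, we can write
\begin{equation}\label{Eq:Pell}
g=\begin{pmatrix}r+bs&2cs\\-2as&r-bs\end{pmatrix},\qquad r,s\in\K[z],\quad r^2-\Delta s^2=1.
\end{equation}
The group $\langle g\rangle$ is unbounded exactly when $r\notin\K$.

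Conversely, given such data, $G$ contains $\{(tx,ty,z)\}$ and the map \eqref{Eq:Pell}. Write $q=\ell_1\ell_2$ over $\K(z,\sqrt\Delta)$. Differentiating the Pell equation shows that $s$ divides $r'$. So
\[\dlog\ell_1\wedge\dlog\ell_2\wedge\dlog(r+s\sqrt\Delta)=\pm\frac{r'}{s}\cdot\frac{dx\wedge dy\wedge dz}{q}\]
is regular outside $X$. By Lemma~\ref{Lem:Log}, $X$ is not a fence, and the first part applies.
\end{proof}

\subsection{Actions of non-abelian free groups}\label{Sec:Markov}
Assume that $T=1$ and that $G$ is not virtually cyclic. By Proposition~\ref{Prop:Fib} and Corollary~\ref{Cor:Bounded}, we are in case $c)$ of Proposition~\ref{Prop:Tri} with $G_0$ finite. So $S$ is the complement of a triangle of $K$-lines in a smooth cubic surface. After translating and scaling the coordinates given by these lines, $\bS$ has equation
\begin{equation}\label{Eq:Markov}
\xi\eta\zeta+\xi^2+\eta^2+\zeta^2=\alpha\xi+\beta\eta+\gamma\zeta+\delta,\qquad\alpha,\beta,\gamma,\delta\in\bK.
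\end{equation}
The coordinates are unique up to changing two signs, so $\Gal$ acts on them by such changes. The \emph{Vieta involution} in $\zeta$ replaces $\zeta$ by the other root $\zeta'$ of \eqref{Eq:Markov}:
\begin{equation}\label{Eq:Vieta}
\zeta+\zeta'=\gamma-\xi\eta,\qquad\zeta\zeta'=\xi^2+\eta^2-\alpha\xi-\beta\eta-\delta.
\end{equation}
The three Vieta involutions generate a free product $\mathcal V$ of three groups of order two, which has finite index in $\Aut(\bS)$ (\cite{EH74}; see also \cite{CL09}). We call the images of $(\xi,\eta,\zeta)$ under $\mathcal V$ \emph{Markov triples}.

Write $\xi=-(u+u^{-1})$, and let
\[\eta_0=\frac{2\beta-\gamma\xi}{4-\xi^2},\qquad \zeta_0=\frac{2\gamma-\beta\xi}{4-\xi^2},\qquad w_\pm=\eta-\eta_0-u^{\pm1}(\zeta-\zeta_0).\]
Equation \eqref{Eq:Markov} becomes
\begin{equation}\label{Eq:Conic}
w_+w_-=\frac{Q}{4-\xi^2},\qquad Q=(\xi^2-4)(\xi^2-\alpha\xi-\delta)+\beta^2+\gamma^2-\beta\gamma\xi.
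\end{equation}
With $w=w_+$, it follows that
\begin{equation}\label{Eq:Eta}
\eta=\eta_0+\lambda w+\mu w^{-1},\qquad\lambda,\mu\in\bK(u),\quad\lambda\mu=Q/(\xi^2-4)^2.
\end{equation}
The Poincar\'e residue $\omega$ of \eqref{Eq:Markov} is a regular $2$-form on $S$, defined over $K$, and it equals $\pm\dlog u\wedge\dlog w$. Put $\Omega=\omega\wedge df$. For each $c\in\K$ the form $\Omega/(f-c)$ is logarithmic, so it has at most simple poles. Hence $\Omega$ is regular on $\A^3$.

\begin{lem}\label{Lem:Val}
Let $c\in\K$, and extend the $(f-c)$-adic absolute value to an algebraic closure of $\K(x,y,z)$. For a suitable Markov triple, independent of $c$, we have
\[|\xi|=|\eta|=|\zeta|=1,\qquad|\alpha|,|\beta|,|\gamma|,|\delta|\le1,\]
and the residues of $\xi$ and $\eta$ are algebraically independent over $\K$.
\end{lem}
\begin{proof}
For $a\neq0$, let $\bar a$ be the residue of $a/a_0$, where $a_0\in\bK$ and $|a_0|=|a|$. It is defined up to $\K^*$. If the $\bar a_i$ are linearly independent over $\K$, then $|\sum c_ia_i|=\max|c_ia_i|$ for all $c_i\in\bK$.

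Start with any Markov triple. By Lemma~\ref{Lem:Log}, the form $\Omega/(f-c)$ has a pole along the prime divisor $f=c$. In a suitable finite extension its residue is a multiple of $\dlog\bar u\wedge\dlog\bar w$. So $\bar u$ and $\bar w$ are algebraically independent. In particular $|\xi|\ge1$ and $\bar\xi\in\K(\bar u)\setminus\K$.

By \eqref{Eq:Eta} there are two possibilities. If $\max(|\lambda w|,|\mu w^{-1}|)\ge|\eta_0|$, then $\bar\eta$ is transcendental over $\K(\bar u)$. Otherwise $\bar\eta=\bar\eta_0$, which is a non-zero rational function of $\bar\xi$ vanishing at $\bar\xi=\infty$. In both cases $1,\bar\xi,\bar\xi^2,\bar\eta,\bar\eta^2$ are linearly independent, and \eqref{Eq:Vieta} gives
\begin{equation}\label{Eq:Max}
|\zeta\zeta'|=\max(|\xi|^2,|\eta|^2,|\alpha\xi|,|\beta\eta|,|\delta|).
\end{equation}
The same holds with the coordinates permuted.

The group $\ker\chi\subset\Aut(\bS)$ contains $[G,G]$, hence a non-abelian free subgroup of $\mathcal V$. Viewing $\mathcal V$ as the reflection group of an ideal triangle, we find a hyperbolic element $g\in\mathcal V\cap\ker\chi$. Its cyclically reduced word contains all three letters. Its axis gives a doubly infinite sequence of Markov triples, shifted by $g$, in which each triple comes from the previous one by a Vieta move. Consecutive moves change different entries, and every entry is changed infinitely often. The squares of the entries lie in $\K(x,y,z)$, where $g$ preserves the absolute value. So the absolute values of the entries are periodic. Let $m\ge1$ be their maximum.

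Each entry is kept by at least one move. If a move keeps an entry of absolute value $m$, then by \eqref{Eq:Max} the new entry also has absolute value $m$, and the next move keeps it. By induction and periodicity, all entries have absolute value $m$. Now \eqref{Eq:Max} gives $|\alpha|,|\beta|,|\gamma|\le m$ and $|\delta|\le m^2$. Then $m^2=|\xi\eta|=|\gamma-\zeta-\zeta'|\le m$, so $m=1$.

For a triple on the axis we thus have $|\eta_0|\le1$ and $|\lambda\mu|=1$. The first possibility above holds, which proves the last assertion.
\end{proof}

\begin{cor}\label{Cor:Model}
For this triple, $\alpha,\beta,\gamma,\delta\in\K[f]$ and $A=\K[f,\xi,\eta,\zeta]$.
\end{cor}
\begin{proof}
As $\Gal$ acts on $\xi$ by signs, we can write $\xi=\kappa\xi_0$ with $\xi_0\in\OO(S)$ and $\kappa^2\in K^*$. Since $f-c$ is prime and $|\xi|=1$, the function $\kappa^2$ has even order at every $c\in\K$. So $\kappa\in K$, and then $\xi\in A$. In the same way $\eta,\zeta\in A$. The coefficients therefore lie in $K$, and so in $\K[f]$.

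Put $R=\K[f,\xi,\eta,\zeta]$. A cubic \eqref{Eq:Markov} is smooth at infinity, hence integral, so $R/(f-c)$ is a domain of dimension two. By Lemma~\ref{Lem:Val} it injects into $A/(f-c)$. Remark~\ref{Rem:Div} gives $R=A$.
\end{proof}

\begin{prop}\label{Prop:A3}
Let $\alpha,\beta,\gamma,\delta\in\K[t]$. The hypersurface $Y\subset\A^4$ defined by \eqref{Eq:Markov} is isomorphic to $\A^3$ if and only if, up to permuting $\xi,\eta,\zeta$, changing two signs and making an affine change of $t$, one of the following holds:

$1)$ $\alpha,\beta,\gamma$ are constant and $\delta=t$;

$2)$ $\alpha=t$, and $\beta$, $\gamma$, $\delta+2t$ are constant, with $\beta\neq\gamma$.

\noindent In suitable coordinates on $Y$, the resulting functions $t$ are, up to a constant, exactly the polynomials $f$ of Theorem~$\ref{Thm:Class}\,ii)$.
\end{prop}
\begin{proof}
Assume $Y\simeq\A^3$. By the Lefschetz principle we may take $\K=\C$. Expanding \eqref{Eq:Conic} shows that the degree of $Q$ in $t$ is
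\[n=\max(\deg\alpha,\deg\delta,2\deg\beta,2\deg\gamma).\]
We claim that $n\le2$, and may suppose $n\ge1$. By \eqref{Eq:Conic}, a general fibre $Y_0$ of $\xi\colon Y\to\C$ is a smooth surface $w_+w_-=p(t)$, where $p$ has $n$ simple roots. The spheres over paths joining these roots identify $H_2(Y_0,\Z)$ with
\[\Lambda=\Big\{(a_i)\in\Z^n\ \Big|\ \sum a_i=0\Big\}.\]
A loop around $\xi=\pm2$ exchanges $w_+$ and $w_-$, so it acts on $\Lambda$ by $-\sigma_\pm$ for some permutation $\sigma_\pm$.

We use the following standard fact \cite{NN00}. For a polynomial function on $\C^3$ and a distinguished system of paths, the reduced integral homology of the general fibre is a direct sum of groups $V_c$ of vanishing cycles, one for each $c\in\C$, and $V_c$ contains the image of $1-h_c$, where $h_c$ is the monodromy around $c$. Let $(e_i)$ be the standard basis of $\Z^n$ and put $\mathbf 1=\sum e_i$. Then
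\[v_\pm=(1+\sigma_\pm)(\mathbf 1-ne_1)=2\cdot\mathbf 1-n(e_1+\sigma_\pm e_1)\in V_{\pm2}.\]
Since $v_+-v_-\in n\Lambda$ and the sum is direct, we get $v_+\in n\Lambda$. So $n$ divides $2$, proving the claim. By symmetry, $\alpha,\beta,\gamma$ have degree at most $1$ and $\delta$ has degree at most $2$.

Next, a smooth surface $Z\subset\C^3$ with equation $\xi\eta\zeta+q=0$, where $\deg q\le2$, has $H^2(Z,\C)\neq0$. Indeed, $H^2(Z,\C)\simeq H^3(\C^3\setminus Z,\C)$, and the integral of $d\xi\wedge d\eta\wedge d\zeta/(\xi\eta\zeta+q)$ over a large torus $|\xi|=|\eta|=|\zeta|=\mathrm{const}$ is $(2\pi i)^3$.

If $\deg\delta=2$, completing the square in $t$ gives $Y$ an equation $s^2=\xi\eta\zeta+q$. The fixed locus of $s\mapsto-s$ is such a surface $Z$. By Smith's theorem \cite[Chapter~III]{Bre72}, the fixed locus of an involution of $\C^3$ is $\Z/2\Z$-acyclic, a contradiction. So $Y$ has an equation $F_0=t\ell$, where $F_0$ is a cubic of the form \eqref{Eq:Markov} and $\ell\in\C[\xi,\eta,\zeta]$ has degree at most one. We have $\ell\neq0$, since otherwise $Y=Z\times\A^1$. If $\ell$ is constant, we get $1)$.

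Suppose that $\ell$ is not constant. Then $Y\setminus\{\ell=0\}$ is the complement of a plane in $\A^3$, and $Y\cap\{\ell=0\}=\Gamma\times\A^1$ with $\Gamma=\{F_0=\ell=0\}$. Since $\ell$ generates the units of the former modulo constants, it is prime in $\OO(Y)$. So $\Gamma$ is an integral curve of Euler characteristic $1$, and it has a single point at infinity. A line that is not a side of the triangle at infinity meets that triangle in at least two points. We may thus assume $\ell=\xi-e$. The conic $\Gamma$ must be a parabola, so $e=\pm2$. Changing two signs, we get $e=2$ and $\beta\neq\gamma$, which is $2)$.

In case $1)$, the functions $\xi,\eta,\zeta$ are coordinates on $Y$. In case $2)$, put
\[x=\xi-2,\qquad y=\eta+\zeta-\gamma/2,\qquad z=t-\eta\zeta-x-4.\]
In the coordinates $x,y,z,\eta$ of $\A^4$, the equation of $Y$ reads
\[(\beta-\gamma)\eta=y^2-xz+4-\gamma^2/4-(\delta+2t).\]
So $x,y,z$ are coordinates on $Y$, in which $\eta=a(y^2-xz)+b$ and $t-4=x+z+\eta(y+c-\eta)$. Here $a=1/(\beta-\gamma)$ and $c=\gamma/2$, and every triple $(a,b,c)$ with $a\ne0$ occurs.
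\end{proof}

\begin{rem}\label{Rem:Nagata}
For the second family, the Vieta involution in $\xi$ exchanges $x$ and $z$. The one in $\zeta$ is $(x,y,z)\mapsto(x,\,-y-xq,\,z+2yq+xq^2)$. For $q=y^2-xz$, this is Nagata's automorphism followed by $y\mapsto-y$.
\end{rem}

\begin{proof}[Proof of Theorem~$\ref{Thm:Class}$]
If $T\neq1$, apply Proposition~\ref{Prop:Torus}, which also gives the converse in case $i)$. If $T=1$, then either $G$ is virtually $\Z$, or Corollary~\ref{Cor:Model} and Proposition~\ref{Prop:A3} give the equations of $ii)$.

Conversely, let $X$ have one of these equations. By Proposition~\ref{Prop:A3}, the group $\mathcal V$ acts on $\A^3$ and fixes $f$. For a root $c_0$ of $P$, the logarithmic form $\Omega/(f-c_0)$ is regular outside $X$, so $X$ is not a fence. As $G$ is not virtually abelian, Theorem~\ref{Thm:Main} and Proposition~\ref{Prop:Torus} show that it is virtually free. The normal subgroup $\ker\chi$ contains $\mathcal V$ with finite index, so it is infinite and finitely generated. Such a subgroup of a virtually free group has finite index. Hence $\mathcal V$ has finite index in $G$. Case $iii)$ occurs by Example~\ref{Exa:Z} below.
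\end{proof}

\subsection{The case of virtually cyclic groups}
\begin{exa}\label{Exa:Z}
Let $q=x^2+xyz+y^2$. The Pell equation for $\Delta=z^2-4$ has the solution $(z/2,1/2)$, so the stabiliser of $\{q=0\}$ is virtually $\K^*\times\Z$. Let $X=\{q=1\}$. Since $0$ is the only critical value of $q$, the group $\Aut(\A^3,X)$ fixes $q$. It contains the map \eqref{Eq:Pell} and meets $\K^*$ in $\{\pm1\}$, so it is virtually $\Z$.

The smooth surface $X$ carries the regular form $\dlog x\wedge\dlog y$, which is its Poincar\'e residue. By Lemma~\ref{Lem:Log}, it has no $\A^1$-fibration.
\end{exa}

\begin{thebibliography}{KKMR97}
\bibitem[Abb25]{Abb25} M.~Abboud, \emph{A dynamical characterisation of smooth cubic affine surfaces of Markov type}, arXiv:2512.10455.
\bibitem[AP07]{AP07} I.~Arzhantsev and A.~Petravchuk, \emph{Closed polynomials and saturated subalgebras of polynomial algebras}, Ukrainian Math. J. \textbf{59} (2007).
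\bibitem[BB67]{BB67} A.~Bia{\l}ynicki-Birula, \emph{Remarks on the action of an algebraic torus on $k^n$, I and II}, Bull. Acad. Polon. Sci. \textbf{14} (1966) and \textbf{15} (1967).
\bibitem[BS15]{BS15} J.~Blanc and I.~Stampfli, \emph{Automorphisms of the plane preserving a curve}, Algebr. Geom. \textbf{2} (2015); arXiv:1304.2549.
\bibitem[Bre72]{Bre72} G.~Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.
\bibitem[CJ24]{CJ24} S.~Cantat and S.~Jang, \emph{Orbits of automorphism groups of affine surfaces over $p$-adic fields}, arXiv:2410.08579.
\bibitem[CL09]{CL09} S.~Cantat and F.~Loray, \emph{Dynamics on character varieties and Malgrange irreducibility of Painlev\'e VI equation}, Ann. Inst. Fourier \textbf{59} (2009).
\bibitem[CGM15]{CGM15} S.~Chakraborty, R.~V.~Gurjar and M.~Miyanishi, \emph{Factorially closed subrings of commutative rings}, Algebra Number Theory \textbf{9} (2015).
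\bibitem[EH74]{EH74} M.~H.~\`El'-Huti, \emph{Cubic surfaces of Markov type}, Mat. Sb. \textbf{93} (1974).
\bibitem[FK18]{FK18} J.-P.~Furter and H.~Kraft, \emph{On the geometry of the automorphism groups of affine varieties}, arXiv:1809.04175.
\bibitem[Goo69]{Goo69} J.~E.~Goodman, \emph{Affine open subsets of algebraic varieties and ample divisors}, Ann. of Math. \textbf{89} (1969).
\bibitem[GHK15]{GHK15} M.~Gross, P.~Hacking and S.~Keel, \emph{Mirror symmetry for log Calabi--Yau surfaces I}, Publ. Math. IH\'ES \textbf{122} (2015).
\bibitem[Jan23]{Jan23} S.~Jang, \emph{Tropical dynamics of Markov surfaces}, preprint, 2023.
\bibitem[KKMR97]{KKMR97} S.~Kaliman, M.~Koras, L.~Makar-Limanov and P.~Russell, \emph{$\C^*$-actions on $\C^3$ are linearizable}, Electron. Res. Announc. Amer. Math. Soc. \textbf{3} (1997).
\bibitem[Kam75]{Kam75} T.~Kambayashi, \emph{On the absence of nontrivial separable forms of the affine plane}, J. Algebra \textbf{35} (1975).
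\bibitem[KS06]{KS06} M.~Kontsevich and Y.~Soibelman, \emph{Affine structures and non-Archimedean analytic spaces}, in: The unity of mathematics, Birkh\"auser, 2006.
\bibitem[Miy85]{Miy85} M.~Miyanishi, \emph{Normal affine subalgebras of a polynomial ring}, in: Algebraic and topological theories (Kinosaki, 1984), Kinokuniya.
\bibitem[NN00]{NN00} W.~Neumann and P.~Norbury, \emph{Vanishing cycles and monodromy of complex polynomials}, Duke Math. J. \textbf{101} (2000).
\bibitem[Per26]{Per26} A.~Perepechko, \emph{Neutral components of automorphism groups of (semi)rigid affine varieties}, arXiv:2609.10401.
\bibitem[PZ22]{PZ22} A.~Perepechko and M.~Zaidenberg, \emph{Automorphism groups of rigid affine surfaces: the identity component}, arXiv:2208.09738.
\bibitem[Ren68]{Ren68} R.~Rentschler, \emph{Op\'erations du groupe additif sur le plan affine}, C. R. Acad. Sci. Paris \textbf{267} (1968).
\bibitem[Ser97]{Ser97} J.-P.~Serre, \emph{Galois cohomology}, Springer, 1997.
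\bibitem[Zar54]{Zar54} O.~Zariski, \emph{Interpr\'etations alg\'ebrico-g\'eom\'etriques du quatorzi\`eme probl\`eme de Hilbert}, Bull. Sci. Math. \textbf{78} (1954).
\end{thebibliography}

\end{document}
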